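\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\pp}{{\mathfrak p}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
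\title[On volumes of lc pairs in characteristic $p$]{On volumes of log canonical pairs in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a prime $p$ and a DCC set $I\subset[0,1]$. We show that the volumes of $n$-dimensional projective log canonical pairs $(X,\Delta)$ of characteristic $p$ with coefficients in $I$ satisfy the DCC, and that a fixed multiple of $K_X+\Delta$ defines a birational map whenever $K_X+\Delta$ is big. For threefolds this is unconditional, for every $p$. In higher dimension the only hypothesis is the existence of log resolutions over $F$-finite fields.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The classification of varieties of general type consists of two tasks. The first is to find a canonical representative of each birational class, and it belongs to the minimal model program (MMP). The second is to show that, for fixed dimension and volume, these classes fall into finitely many families.

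In characteristic $0$, the second task rests on the uniform birationality of pluricanonical maps \cite{HM06,Takayama06,Tsuji06} and on its extension to pairs by Hacon, M\textsuperscript{c}Kernan and Xu. They proved the conjecture of Alexeev and Koll\'ar that the volumes of log canonical pairs with coefficients in a DCC set again form a DCC set \cite[1.3]{HMX14}. This theorem is the basis of the ACC for log canonical thresholds and of the boundedness of the moduli of stable varieties. Its proof uses vanishing theorems, generic smoothness, invariance of plurigenera and the MMP.

In characteristic $p>0$ the first three tools fail. Frobenius techniques have nevertheless led to the MMP for threefolds when $p>3$, beginning with the construction of flips by Hacon and Xu \cite{HX15,Birkar16,BW17,HW22}. Much less is known about the second task. Surfaces are treated in \cite{Ekedahl88,Alexeev94,HK19,Das20}. In dimension $3$, Zhang bounded the pluricanonical maps of minimal threefolds which are irregular or Gorenstein \cite{Zhang20}, and there are boundedness theorems for weak Fano threefolds \cite{Sato24,Jiang26}.

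Our main result establishes the conjecture of Alexeev and Koll\'ar for threefolds in every characteristic, and reduces it to resolution of singularities in every dimension. We write $(\mathrm R_n)$ for the existence of log resolutions in dimension $\le n$ over $F$-finite fields of characteristic $p$ (see Subsection \ref{ss-res}).

\begin{theorem}\label{t-main}
Fix a prime $p$, a positive integer $n$ and a DCC set $I\subset[0,1]$. If $n\ge4$, assume $(\mathrm R_n)$. Let $\mathfrak D$ be the class of projective log canonical pairs $(X,\Delta)$ of dimension $n$, over algebraically closed fields of characteristic $p$, with coefficients in $I$.
\begin{enumerate}
\item The set $\{\vol(K_X+\Delta)\mid (X,\Delta)\in\mathfrak D\}$ satisfies the DCC.
\end{enumerate}
Moreover, there are $m_0\in\N$ and $\gamma>0$, depending only on $n$, $p$ and $I$, such that if $(X,\Delta)\in\mathfrak D$ and $K_X+\Delta$ is big, then
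\begin{enumerate}
\setcounter{enumi}{1}
\item $|\lfloor m(K_X+\Delta)\rfloor|$ defines a birational map for every $m\ge m_0$, and
\item $K_X+\Delta-\gamma\lceil\Delta\rceil$ is big.
\end{enumerate}
\end{theorem}

As a consequence we obtain log birational boundedness.

\begin{cor}\label{c-main}
Under the same hypotheses, for every $v>0$ there is an integer $N$ with the following property. If $(X,\Delta)\in\mathfrak D$ and $0<\vol(K_X+\Delta)\le v$, then $X$ is birational to a variety $X_0\subset\PP^N$ of degree at most $N$, on which the transform of $\Supp\Delta$ and the divisors exceptional over $X$ have total degree at most $N$.
\end{cor}

The proof makes no use of the MMP, which is why $p=2,3$ are allowed. The constants are not effective. We also do not prove that the log canonical models themselves are bounded.

\subsection{Sketch of the proof}
In characteristic $0$ one restricts to non-klt centers through a general point and argues by induction, since these centers are of log general type. In characteristic $p$ a variety of general type may be covered by rational curves, so this induction cannot start. What survives is that the \emph{generic fiber} of a fibration is regular and of log general type over an imperfect field. It may be geometrically non-reduced.

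Suppose that $(X,\Delta)$ is log smooth. We take an integral divisor $H$ comparable to $m(K_X+\Delta)+K_X+\lceil\Delta\rceil$, where $m$ is the first integer for which the Seshadri constant at a generic point exceeds a fixed number. We must bound $m$. There are three steps.

First, we construct a fibration $X\dashrightarrow Y$ whose generic fiber has bounded degree with respect to $H$, multiplicities included, and whose base is as large as we wish (Theorem \ref{t-fib}). In characteristic $0$, fibrations of this kind are obtained by differentiating a family of divisors in the direction of the parameter \cite{EKL95,Nakamaye03,HK03,AI20}. Inseparability defeats that argument. We use instead that $H-K_X$ is effective, which lets us differentiate on $X$ itself at a bounded cost.

Second, we prove an asymptotic lifting theorem (Theorem \ref{t-lift}). It shows that if $m$ is large, then $K_X+\Delta$ has very small volume on the generic fiber. It also shows that the volume is constant in log regular families. This is our substitute for the extension theorems of \cite{Siu98,HM10}. As in \cite{Schwede14,HX15}, we lift the sections in the image of the Frobenius trace. We then argue with a threshold, in the spirit of \cite{PS14,Ejiri17}.

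Third, we prove the DCC for birationally bounded pairs over imperfect fields (Proposition \ref{p-bdd}). In particular the volume on the generic fiber cannot be very small. The reduction to toroidal valuations follows \cite[\S5]{HMX13}. Since regularity is not preserved by field extensions, we replace Noetherian induction by an ultraproduct (cf.\ \cite{dFM09}).

\section{Preliminaries}
\subsection{Notation and conventions}
All schemes have characteristic $p$. We denote by $k$ an algebraically closed field, by $F$ the absolute Frobenius, and by $q$ the power $p^e$. A \emph{variety} over a field $\kappa$ is an integral separated $\kappa$-scheme of finite type; it need not be geometrically reduced. Degrees and volumes are computed over $\kappa$. An \emph{snc pair} is a regular integral scheme together with an $\R$-divisor with coefficients in $[0,1]$ and simple normal crossing support. Its strata are regular, but need not be smooth. For singularities of pairs we follow \cite{KM98}.

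We regard $H^0(D)=H^0(\lfloor D\rfloor)$ as a space of rational functions. Canonical divisors on birational models are defined by the same rational form. We write $D\preceq D'$ if $D'-D$ is pseudo-effective, and $D\prec D'$ if $D'-D$ is big.

The following facts hold for a projective variety of dimension $d$ over any field (see \cite{Lazarsfeld04,Cutkosky15,Keeler03}).
\begin{itemize}
\item The volume is continuous. If $A,B$ are nef and $A^d>dA^{d-1}\cdot B$, then $A-B$ is big (Siu's inequality).
\item On a suitable birational model, a big $\Q$-divisor is the sum of an effective divisor and an ample divisor of nearly the same volume (Fujita approximation).
\item If $A$ is ample and $\mathcal F$ is coherent, there is $l_0$ such that $H^i(\mathcal F(lA+N))=0$ for all $i>0$, all $l\ge l_0$ and all nef Cartier divisors $N$ (Fujita vanishing).
\item If $D$ is big, $l_i\to\infty$, and $D_i$ are Cartier divisors such that the $D_i-l_iD$ have fixed support and bounded coefficients, then $|D_i|\ne\emptyset$ for $i\gg0$.
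\end{itemize}

Let $X$ be a normal projective $k$-variety, and let $k\subset\kappa\subset k(X)$ be a subfield over which $k(X)$ has transcendence degree $d$. A finite dimensional $\kappa$-subspace $U\subset k(X)$ defines a linear system on every projective $\kappa$-model of $k(X)$. We put $\deg_\kappa U=M^d$, where $M$ is the moving part on a model where it is free. This number increases with $U$ and is unchanged when $U$ is multiplied by a nonzero function. For a Cartier divisor $D$ on $X$ we put
$$\vol_\kappa(D)=\sup_{l>0}\ l^{-d}\deg_\kappa\big(\kappa\cdot H^0(X,lD)\big).$$
The supremum may be taken over sufficiently divisible $l$. By Fujita approximation, $\vol_k(D)=\vol(D)$.

\subsection{Resolution of singularities}\label{ss-res}
Our hypothesis is the following.
\begin{quote}
$(\mathrm R_n)$ Let $Z$ be a projective variety of dimension at most $n$ over an $F$-finite field of characteristic $p$, and let $S\subsetneq Z$ be closed. Then there is a projective birational morphism $Z'\to Z$ such that $Z'$ is regular and the union of the exceptional locus with the preimage of $S$ is a simple normal crossing divisor.
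\end{quote}
This is a theorem for $n\le3$ by \cite{CP19,CJS20,KW21}; see also \cite[\S2]{BMP23}. Recent announcements in higher dimension are reported in \cite{PS26}. We do not use them, and we stress that $(\mathrm R_n)$ includes imperfect fields. \emph{From now on we assume $(\mathrm R_n)$.}

\subsection{The trace map}
Let $Z$ be regular and essentially of finite type over an $F$-finite field. The trace $\Tr^e:F^e_*\omega_Z\to\omega_Z$ is surjective. It is compatible with birational maps and with residues along regular divisors. In terms of a local $p$-basis $x_1,\dots,x_r$, it sends $x^a\,dx$ to $x^{(a+1)/q-1}dx$ if all the exponents are integers, and to $0$ otherwise. Thus $\Tr^e$ maps $H^0(K_Z+qD)$ into $H^0(K_Z+\lceil D\rceil)$ for every $\R$-divisor $D$.

The next two lemmas are variants of known statements (cf.\ \cite[\S2.3]{HX15} and \cite{Keeler08,Schwede14}).

\begin{lemma}\label{l-trace}
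Let $Z$ be a regular projective variety over an $F$-finite field. Let $P$ be an ample $\Q$-divisor such that $\{P\}$ has snc support and $rP$ is integral for some $r=p^{e_0}$. Let $A$ be a nef Cartier divisor. Then every sufficiently large multiple $j$ of $r$ has the following property. For every integer $h\ge0$ and every divisor $D\ge0$, if $M=(j-1)P+hA$, then
$$\Tr^e:H^0(K_Z+qM-D)\to H^0(K_Z+\lceil M\rceil)$$
is surjective for $e\gg0$.
\end{lemma}
\begin{proof}
We have $\lceil M\rceil=M+\{P\}=jP+hA+\lceil -P\rceil$. By the local formula, $F^{e_0}_*\omega_Z(-r\{P\})\to\omega_Z$ is surjective. Apply Fujita vanishing to its kernel and to the kernel of $F_*\omega_Z\to\omega_Z$. For $j\gg0$, all $h\ge0$ and all powers $q'\ge r$ of $p$, we obtain surjections
\begin{gather*}
H^0(K_Z+rM)\to H^0(K_Z+\lceil M\rceil),\\
H^0(K_Z+pq'M)\to H^0(K_Z+q'M).
\end{gather*}
As $Z$ is regular, $F^{e_1}_*\omega_Z(-D)\to\omega_Z$ is surjective for some $e_1$. By Serre vanishing, $H^0(K_Z+p^{e_1}q'M-D)\to H^0(K_Z+q'M)$ is then surjective for $q'\gg0$. Now compose these maps.
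\end{proof}

\begin{lemma}\label{l-gen}
Let $(Z,\Sigma)$ be a projective snc pair of dimension $d$ over an $F$-finite field, with $\Sigma$ reduced. Let $M$ be a free and big divisor, and let $\phi:Z\to\bar Z$ be the birational contraction that it defines. Then $K_Z+\Sigma+(d+1)M$ is globally generated wherever $\phi$ is an isomorphism.
\end{lemma}
\begin{proof}
Write $M=\phi^*\bar M$ with $\bar M$ ample and free. By Serre vanishing, the sheaf $\phi_*F^e_*(\omega_Z(\Sigma))\otimes\OO((d+1)\bar M)$ is $0$-regular with respect to $\bar M$ for $e\gg0$. So it is globally generated. We conclude because $F^e_*(\omega_Z(\Sigma))\to\omega_Z(\Sigma)$ is surjective.
\end{proof}

\subsection{Seshadri constants}
In this subsection $X$ is a smooth projective $n$-fold over $k$, and $\KK=k(X)$. Fix an algebraically closed field $\Omega$ of infinite transcendence degree over $k$. A point $x\in X(\Omega)$ is \emph{generic} if it lies over the generic point of $X$. The group $\operatorname{Aut}(\Omega/k)$ permutes the generic points transitively.

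For a big $\R$-divisor $D$, let $\varepsilon(D)$ be the supremum of the ratios $s/l$, where $l>0$ is real and some integral divisor $N\prec lD$ separates $s$-jets at a generic point. The function $\varepsilon$ is positive, homogeneous and increasing with respect to $\preceq$. Hence it is continuous on the big cone. If $D$ is an ample $\Q$-divisor and $x$ is generic, then
\begin{equation}\label{e-sesh}
\varepsilon(D)\ge\inf_{x\in C\subset X_\Omega}\frac{D\cdot C}{\mult_xC},
\end{equation}
where $C$ runs over the irreducible curves through $x$ (see \cite[5.1.17]{Lazarsfeld04} and \cite{MS14}).

An integral divisor $H$ is \emph{separating} if it has sections $t_0,\dots,t_n$ such that the $z_i=t_i/t_0$, $1\le i\le n$, form a separating transcendence basis of $\KK/k$. The following two lemmas use the method of \cite{MS14}.

\begin{lemma}\label{l-sesh}
Let $D$ be a big $\R$-divisor.
\begin{enumerate}
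\item Let $a\in\{0,1\}$ and let $N_0$ be an integral divisor. If $\varepsilon(D)>p^an$, then $H^0(N_0+qD)$ spans $\KK$ over $\KK^{p^aq}$ for $q\gg0$.
\item If $\varepsilon(D)>pn$, then $K_X+\lceil D\rceil$ is separating.
\item If $\varepsilon(D)>n$, then $K_X+2D$ is pseudo-effective.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Choose $N,l,s$ as in the definition, with $s/l>p^an$. For $q\gg0$ the divisor $N_0+\lfloor qD\rfloor-\lfloor q/l\rfloor N$ has a nonzero section. Hence $N_0+\lfloor qD\rfloor$ separates $(p^anq)$-jets at a generic point $x$. Its sections therefore span $\OO_{X_\Omega,x}/\mm_x^{[p^aq]}=\KK\otimes_{\KK^{p^aq}}\Omega$.

(2) Apply $\Tr^e$ to (1), with $N_0=K_X$ and $a=1$. We find that $H^0(K_X+\lceil D\rceil)$ spans $\KK$ over $\KK^p$. So the differentials of the ratios of its elements span $\Omega^1_{\KK/k}$.

(3) By (1), the bundle $F^{e*}F^e_*\OO_X(\lfloor qD\rfloor)$ is generically globally generated for $q\gg0$. So its determinant is effective. The filtration by powers of the ideal of the diagonal shows that this determinant is $q^n(\lfloor qD\rfloor+\frac{q-1}2K_X)$. Now let $q\to\infty$.
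\end{proof}

\begin{lemma}\label{l-bir}
If $H$ is separating and $D$ is an integral divisor with $D\succ(n+1)H$, then $|K_X+D|$ defines a birational map.
\end{lemma}
\begin{proof}
Put $D'=D-H$. As $D'-nH$ is big, $H^0(K_X+q(D'-nH))$ spans $\KK$ over $k(z)$ for $q\gg0$. Multiply by the sections $t_0^{nq}z^\beta$ with $0\le\beta_i<q$. We see that $H^0(K_X+qD')$ spans $\KK$ over $k(z)^q$. Taking traces, $H^0(K_X+D')$ spans $\KK$ over $k(z)$. Since $H^0(K_X+D)$ contains each $t_iH^0(K_X+D')$, the ratios of its elements generate $\KK$.
\end{proof}

\section{Existence of fibrations with bounded fibers}

\begin{theorem}\label{t-fib}
Fix $c_0>0$ and a function $\eta:\N\to\R_{>0}$. There is an integer $V_{\max}=V_{\max}(n,p,c_0,\eta)$ with the following property. Let $X$ be a smooth projective $n$-fold over $k$, and let $H$ be a separating divisor such that
$$|H-K_X|\ne\emptyset\qquad\text{and}\qquad\varepsilon(H)\le c_0.$$
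Then there are a positive integer $V\le V_{\max}$ and a dominant rational map $f:X\dashrightarrow Y$ to a smooth projective variety of dimension less than $n$, such that
\begin{enumerate}
\item $\vol_\kappa(H)\le V$, where $\kappa=k(Y)$, and
\item if $\dim Y>0$, there is an ample $\Z[\frac1p]$-divisor $G$ on $Y$ such that $\varepsilon(G)>pn$ and $f^*G\prec\eta(V)H$ on any model where $f$ is a morphism.
\end{enumerate}
\end{theorem}

The proof occupies this section. Put $R_l=H^0(X,lH)$, $l_0=n+2$ and $b=2n+3$. Fix sections $t_0,\dots,t_n\in R_1$ as in the definition of a separating divisor, and a nonzero section $w$ of $H-K_X$. The Jacobian
$$J=t_0^{n+1}\,dz_1\wedge\dots\wedge dz_n$$
is a nonzero section of $K_X+(n+1)H$.

\subsection{Propagation of multiplicities}
Let $D^\alpha$, for $\alpha\in\Z_{\ge0}^n$, be the Hasse derivatives of $\KK$ with respect to $z_1,\dots,z_n$.

\begin{lemma}\label{l-der}
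If $s\in R_l$, then
$$\partial_\alpha s:=(Jw)^{2|\alpha|}\,t_0^{\,l-|\alpha|}\,D^\alpha(s/t_0^l)\ \in\ R_{l+b|\alpha|}.$$
\end{lemma}
\begin{proof}
This is a rational section of $(l+b|\alpha|)H$, and we must show that it is regular. Take an affine open set $U$ which has \'etale coordinates and on which $H$ is trivial. Let $\tau$ be the coordinate on $\mathbb G_m$, and let $x$ denote the $n+1$ coordinates on $U\times\mathbb G_m$. The Jacobian determinant $\delta$ of $T=(\tau t_0,\dots,\tau t_n)$ is a unit times $J$. The Hasse derivative of $g=\tau^ls$ of order $(0,\alpha)$ with respect to $T$ is $(\tau t_0)^{l-|\alpha|}D^\alpha(s/t_0^l)$. It is the coefficient of $u^{(0,\alpha)}$ in $g(x+\xi)$, where $\xi(u)$ solves $T(x+\xi)=T(x)+u$.

Substitute $\xi=\delta\xi'$ and $u=\delta^2u'$, and multiply by the adjugate $\mathsf A$ of the Jacobian matrix. The equation becomes
$$\xi'+(\text{terms of higher order in }\xi')=\mathsf Au',$$
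with regular coefficients. So $\xi$ is a power series in $u/\delta^2$ with regular coefficients, and the lemma follows.
\end{proof}

We extend $\partial_\alpha$ linearly to $R_l\otimes\Omega$. At a generic point $x$, the $z_i$ are \'etale coordinates and $t_0Jw$ does not vanish. Hence $\ord_x\partial_\alpha s\ge\ord_xs-|\alpha|$. Also, $\ord_xs\ge i$ if and only if $(\partial_\alpha s)(x)=0$ for all $|\alpha|<i$.

For $x$ generic and $j\ge1$, let $B_j(x)\subset X_\Omega$ be the set of common zeros of the sections $s\in R_{l_0}\otimes\Omega$ with $\ord_xs\ge j$. This set contains $x$, is defined over $k(x)$, and increases with $j$. Put $c_j=b(j+n)+1$.

\begin{lemma}\label{l-prop}
Let $x$ and $y$ be generic, with $y\in B_j(x)$, and let $i,l\ge1$. If $s\in R_l\otimes\Omega$ and $\ord_xs\ge c_j(l+i)$, then $\ord_ys\ge i$.
\end{lemma}
\begin{proof}
We first show that $\ord_xs>(j+n)l$ implies $s(y)=0$. Suppose that $s(y)\ne0$. Put $a=\lfloor(q-1)/l\rfloor$ and
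$$u=s^a\,t_0^{\,q-1-al}\,J\prod_{\nu=1}^n\big(t_\nu-z_\nu(y)t_0\big)^{q-1}.$$
This is a section of $K_X+q(n+1)H$ on $X_\Omega$. By the local formula for the trace, $\Tr^e(u)$ does not vanish at $y$. For $q\gg0$ we have $\ord_xu\ge(j+n)q$. Since $\mm_x^{(j+n)q}\subset(\mm_x^j)^{[q]}$, it follows that $\ord_x\Tr^e(u)\ge j$. Then the section $w\Tr^e(u)\in R_{l_0}\otimes\Omega$ contradicts $y\in B_j(x)$.

Now let $\ord_xs\ge c_j(l+i)$ and $|\alpha|<i$. Then
$$\ord_x\partial_\alpha s>c_j(l+i)-i\ge(j+n)(l+b|\alpha|).$$
So $(\partial_\alpha s)(y)=0$ by the first part.
\end{proof}

We will use the following elementary fact twice.

\begin{lemma}\label{l-span}
Let $(\OO,\mm)$ be a Noetherian local ring which is a localization of a subring $S$. Let $E\subset\OO$ be a field over which $\OO/\mm$ is finite. Suppose that $g_1,\dots,g_r$ generate an $\mm$-primary ideal $\mathfrak b$. Then there is a finite set $S_0\subset S$ such that, for every $i$, the ring $\OO/\mathfrak b^i$ is spanned over $E$ by the elements $ug^\beta$ with $u\in S_0$ and $|\beta|<i$.
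\end{lemma}
\begin{proof}
The $E$-span of $S$ in $\OO/\mathfrak b$ is a finite dimensional subalgebra. It therefore contains the inverses of those of its elements which are units in $\OO/\mathfrak b$, and so it equals $\OO/\mathfrak b$. Choose $S_0$ spanning it, and use induction on $i$.
\end{proof}

Let $S\subset\KK$ be the ring of all fractions $s/t_0^l$ with $s\in R_l$. Its fraction field is $\KK$, because $H$ is big.

\subsection{Construction of the fibration}
Let $d(j)$ be the dimension of $B_j(x)$ at $x$. It does not depend on the generic point $x$, and it is nondecreasing in $j$.

\begin{lemma}\label{l-pos}
If $j>c_0l_0$, then $d(j)\ge1$.
\end{lemma}
\begin{proof}
Suppose that $d(j)=0$. The functions $s/t_0^{l_0}$, with $s\in R_{l_0}\otimes\Omega$ and $\ord_xs\ge j$, then generate an $\mm_x$-primary ideal contained in $\mm_x^j$. Apply Lemma \ref{l-span} to $S\otimes\Omega\subset\OO_{X_\Omega,x}$. There is a constant $l'$ such that $(il_0+l')H$ separates $(ij-1)$-jets at $x$ for all $i$. Hence $\varepsilon(H)\ge j/l_0$, a contradiction.
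\end{proof}

\begin{lemma}\label{l-field}
Suppose that $j'\ge c_j(l_0+j)$ and $d(j)=d(j')=d\ge1$. Then $B_j(x)$ has a unique component $W$ of dimension $d$ through $x$. There is a subfield $k\subset\kappa\subset\KK$, algebraically closed in $\KK$ and of transcendence degree $n-d$, such that $W$ is the closure of the fiber through $x$ of the corresponding rational map.
\end{lemma}
\begin{proof}
Let $W$ be any such component. It is defined over $\overline{k(x)}$. Let $y\in W(\Omega)$ be generic in $W$ over this field. Since $x\in W$, the point $y$ is generic in $X$.

Let $W'$ be a $d$-dimensional component of $B_j(y)$ through $y$. By Lemma \ref{l-prop} we have $B_j(y)\subset B_{j'}(x)$, so $W'$ lies in a component $W''$ of $B_{j'}(x)$. Now $W''$ is defined over $\overline{k(x)}$ and contains $y$. Hence it contains $W$, and in particular $x$. Thus $\dim W''\le d$, and $W'=W''=W$. This proves uniqueness at $y$, and hence at every generic point. Writing $W(x)$ for the unique component, we have also shown that $W(y)=W(x)$.

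Let $k'\supset k$ be the field of definition of $W$. By uniqueness, $\operatorname{Aut}(\Omega/k(x))$ fixes $k'$ pointwise. So $k'^q\subset k(x)$ for some $q$. Let $\kappa$ be the algebraic closure of $k'^q$ in $k(x)\cong\KK$. An automorphism of $\Omega/k$ sending $x$ to $y$ preserves $W$, so it fixes $k'$ pointwise. Hence the functions in $k'^q$ take the same values at $x$ and at $y$. They are therefore constant on $W$, and so are the functions in $\kappa$. This gives $\operatorname{trdeg}_k\kappa\le n-d$. The opposite inequality holds because $y$ is generic in $X$ and lies on a $d$-dimensional variety defined over $k'$.

Since $\kappa$ is algebraically closed in $\KK$, the geometric generic fiber is irreducible of dimension $d$. So its closure is $W$.
\end{proof}

\subsection{The degree of the fiber product}
In this subsection we keep the hypotheses and notation of Lemma \ref{l-field}. Let $\Gamma\subset X\times X$ be the closure over $k$ of the point $(x,y)$, where $y$ is generic in $W$. It has dimension $n+d$.

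Let $l_2$ be a multiple of $l_0$, divisible enough that $\deg_kR_{l_2}\ge\frac12l_2^n\vol(H)$. Choose a projective birational morphism $X'\to X$ on which the moving parts of $|H|$ and $|l_2H|$ are free, together with a morphism $f:X'\to Y$ to a projective model of $\kappa$. By flattening \cite{RG71} and $(\mathrm R_n)$, we may assume that $f$ is flat and $Y$ is smooth. The variety $X'$ need not be normal.

Let $M$ be $1/l_2$ times the moving part of $|l_2H|$, and let $M_1,M_2$ be its pullbacks to $X'\times X'$. Let $\Gamma'$ and $W'$ be the strict transforms of $\Gamma$ and $W$.

\begin{prop}\label{p-deg}
There is a positive integer $C_1=C_1(n,j)$ such that
$$(M_1+M_2)^{n+d}\cdot\Gamma'\le C_1M^n.$$
\end{prop}
\begin{proof}
Let $(\OO,\pp)$ be the local ring of $X\times X$ at the generic point of $\Gamma$. It is regular of dimension $c=n-d$, and it is a localization of $S\otimes S$. We trivialize sections by powers of $t_0\otimes t_0$. Let $\rho(l)$ be the dimension of the image of $R_l\otimes R_l$ in $\OO/\pp^l$. We estimate $\rho(l)$ in two ways.

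\emph{Upper bound.} Put $C=2c_j+1$, and let $\sigma\in R_l\otimes R_l$ vanish to order at least $Cl$ along the diagonal. For $|\beta|<l$, the section $(\partial_\beta\otimes1)\sigma$ vanishes to order at least $2c_jl$ along the diagonal. Its restriction to $\{x\}\times X$ is an element of $R_l\otimes\Omega$ of order at least $2c_jl$ at $x$. By Lemma \ref{l-prop} it has order at least $l$ at $y$. Therefore $\sigma$ has order at least $l$ at $(x,y)$. As $\Gamma$ is generically smooth over $k$, this means that $\sigma\in\pp^l$.

Vanishing to order $Cl$ along the diagonal amounts to the vanishing of the restrictions of $(1\otimes\partial_\alpha)\sigma$ to the diagonal, for $|\alpha|<Cl$. These restrictions lie in $R_{2l+b|\alpha|}$. Hence, for $l\gg0$,
\begin{equation}\label{e-upper}
\rho(l)\le(Cl)^n\dim R_{(2+bC)l}\le 2C^n(2+bC)^n\vol(H)\,l^{2n}.
\end{equation}

\emph{Lower bound.} The sections in $R_{l_0}\otimes k(x)$ of order at least $j$ at $x$ form the kernel of a matrix with at most $j^n$ rows. Its entries are the sections $t_0^{b(j-|\alpha|)}\partial_\alpha s\in R_{l_0+bj}$, where $|\alpha|<j$ and $s$ runs over a basis of $R_{l_0}$. By Cramer's rule, the kernel is spanned by vectors with entries in $R_{l_1}$, where $l_1=j^n(l_0+bj)$. Since $W$ is a component of $B_j(x)$, we obtain sections in $R_{l_1}\otimes R_{l_1}$ which generate a $\pp$-primary ideal.

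Put $\theta=(M_1+M_2)^{n+d}\cdot\Gamma'$. This number is positive because $H$ is separating. Choose $n+d+1$ general sections in $R_{l_2}\otimes R_{l_2}$. They define a morphism $\Gamma'\to\PP^{n+d}$ of degree $l_2^{n+d}\theta$. Their ratios $\zeta_1,\dots,\zeta_{n+d}$ generate a field $E\subset\OO$, and
$$\dim_E\OO/\pp^i\ge l_2^{n+d}\,\theta\, i^c/c!.$$
By Lemma \ref{l-span}, there is an $E$-basis of $\OO/\pp^i$ given by sections of bidegree $(il_1+l',il_1+l')$, where $l'$ is independent of $i$. Multiply these by the monomials in the $\zeta_\nu$ of degree at most $i/l_2$. The products are linearly independent over $k$ in $\OO/\pp^i$. Up to a common unit, they come from $R_l\otimes R_l$ with $l=(l_1+1)i+l'\ge i$. Therefore
$$\rho\big((l_1+1)i+l'\big)\ge\frac{\theta\, i^{2n}}{c!\,(n+d)!}.$$
Compare this with \eqref{e-upper} as $i\to\infty$, and use $\vol(H)\le2M^n$.
\end{proof}

Let $\mu$ be the multiplicity of the geometric generic fiber of $f$. Let $\mu'$ be the multiplicity of the geometric generic fiber of the first projection $\Gamma'\to X'$. Both fibers are supported on $W'$.

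\begin{lemma}\label{l-mu}
We have $\mu\le\mu'^{\,n}$.
\end{lemma}
\begin{proof}
View $\KK$ inside $\Omega(W)$ by restriction of functions. Choose $u_1,\dots,u_d\in\KK$ forming a separating transcendence basis of $\Omega(W)/\Omega$. Then $\mu$ is the inseparable degree of $\KK/\kappa(u)$, and $\mu'$ is the inseparable degree of $k(\Gamma)/k(x)(u)$.

If $g\in\KK$, then $g^{\mu'}$ is separable over $k(x)(u)$. The field $\kappa(u)$ is algebraically closed in $k(x)(u)$, so $g^{\mu'}$ has the same minimal polynomial over both fields. Thus $\KK^{\mu'}\kappa(u)$ is separable over $\kappa(u)$, and $\mu\le[\KK:\KK^{\mu'}]=\mu'^{\,n}$.
\end{proof}

Put $V=V(n,j)=C_1^{n+1}$.

\begin{cor}\label{c-fiber}
We have $M^d\cdot W'\ge1$, $\mu C_1\le V$ and $\vol_\kappa(H)\le V$.
\end{cor}
\begin{proof}
The moving part $M_0$ of $|H|$ is big on $W'$. The divisor $M-M_0$ is effective and does not contain $W'$. So $M^d\cdot W'\ge M_0^d\cdot W'\ge1$. Proposition \ref{p-deg} gives
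$$M^n\,\mu'\,(M^d\cdot W')=M_1^nM_2^d\cdot\Gamma'\le C_1M^n.$$
Hence $\mu'\le C_1$ and $M^d\cdot W'\le C_1$. By Lemma \ref{l-mu} we have $\mu\le C_1^n$, and so
$$l_2^{-d}\deg_\kappa(\kappa\cdot R_{l_2})=\mu\,(M^d\cdot W')\le V.$$
This holds for all sufficiently divisible $l_2$.
\end{proof}

\begin{lemma}\label{l-base}
Suppose that $d<n$, and let $G_1=f_*(M^{d+1})$. Then $G_1$ is a nef $\Q$-divisor class on $Y$, and $f^*G_1\prec2nV\cdot H$. Moreover, for every irreducible curve $C\subset Y_\Omega$ through $f(x)$,
$$G_1\cdot C\ge\lambda\mult_{f(x)}C,\qquad\text{where}\quad
\lambda=\frac1{l_0}\Big\lfloor\frac{\lfloor j'/c_j\rfloor-l_0}V\Big\rfloor.$$
\end{lemma}
\begin{proof}
Since $f$ is flat, $G_1\cdot C=M^{d+1}\cdot f^{-1}(C)\ge0$ for every curve $C$. The scheme $X'\times_YX'$ is irreducible, with support $\Gamma'$ and multiplicity $\mu/\mu'$. Therefore
$$M^{n-1}\cdot f^*G_1=M_1^{n-1}M_2^{d+1}\cdot[X'\times_YX']\le\mu C_1M^n\le VM^n.$$
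By Siu's inequality, $f^*G_1\prec2nV\cdot M\preceq 2nV\cdot H$.

Now let $C$ pass through $f(x)$. Then $f^{-1}(C)$ is irreducible of dimension $d+1$ and contains $x$. Since $d(j')=d$, there is a section $s\in R_{l_0}\otimes\Omega$ with $\ord_xs\ge j'$ which does not vanish on the support of $f^{-1}(C)$. By Lemma \ref{l-prop}, $s$ has order at least $\lfloor j'/c_j\rfloor-l_0$ at a dense set of points of $W$, and hence along $W$.

In the local ring $\OO_W$ of $X_\Omega$ at the generic point of $W$, we have $\mm_W^\mu\subset\mm_{f(x)}\OO_W$. As $\mu\le V$, it follows that $s\in\mm_{f(x)}^{l_0\lambda}\OO_W$. Thus $s^{l_2/l_0}$ is a section of $l_2M$ whose divisor on $f^{-1}(C)$ contains $W'$ with multiplicity at least $l_2\lambda\mult_{f(x)}C$. (To see this, pull back to the normalization of $C$.) Intersect with the nef class $M^d$ and use $M^d\cdot W'\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-fib}]
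Choose integers $j_0<j_1<\dots<j_n$ as follows. Take $j_0>c_0l_0$. Given $j=j_\nu$, put $V=V(n,j)$, and take $j'=j_{\nu+1}$ so large that
$$j'\ge c_j(l_0+j)\qquad\text{and}\qquad\frac{\eta(V)}{2nV}\,\lambda>pn,$$
where $\lambda$ is as in Lemma \ref{l-base}. Let $V_{\max}=\max_\nu V(n,j_\nu)$.

By Lemma \ref{l-pos} we have $1\le d(j_0)\le\dots\le d(j_n)\le n$. So $d(j_\nu)=d(j_{\nu+1})$ for some $\nu$, and the preceding results apply to $j=j_\nu$ and $j'=j_{\nu+1}$. Part (1) is Corollary \ref{c-fiber}. For (2), add a small ample divisor to $\frac{\eta(V)}{2nV}G_1$. The sum has the required properties by Lemma \ref{l-base} and \eqref{e-sesh}. These properties are open, so we may take its coefficients in $\Z[\frac1p]$.
\end{proof}

\section{On lifting sections from a fiber}
Let $(\XX,\Delta)$ be an snc pair and let $f:\XX\to Y$ be a projective surjective morphism. We consider two situations.
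\begin{enumerate}
\item[(a)] $Y$ is the spectrum of a discrete valuation ring essentially of finite type over $\mathbb F_p$, with residue field $\kappa$. The closed fiber $Z$ is integral, and $(\XX,Z+\Delta)$ is an snc pair. We put $G=0$.
\item[(b)] $\XX$ and $Y$ are smooth projective $k$-varieties, $\kappa=k(Y)$, and $Z$ is the generic fiber. We are given a big $\Z[\frac1p]$-divisor $G$ on $Y$ with $\varepsilon(G)>p\dim Y$. If $Y$ is a point, we put $G=0$.
\end{enumerate}
In both cases $(Z,\Delta_Z=\Delta|_Z)$ is a projective snc pair over $\kappa$. We assume that $d=\dim Z$ satisfies $1\le d\le n$.

\begin{theorem}\label{t-lift}
In case {\rm(a)}, $\vol(K_Z+\Delta_Z)$ equals the volume of $K_\XX+\Delta$ on the generic fiber. In case {\rm(b)}, if $D$ is a Cartier divisor, $t>0$ and $K_\XX+\Delta+f^*G\prec tD$, then
$$\vol(K_Z+\Delta_Z)\le t^d\vol_\kappa(D).$$
\end{theorem}

\begin{proof}
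In case (a), semicontinuity gives one inequality. So in both cases we need an upper bound for $\vol(K_Z+\Delta_Z)$, and we may assume that this volume is positive.

\smallskip
\noindent\emph{Step 1. Reductions.}
By continuity we may decrease $\Delta$ slightly, so that it is rational and $\lfloor\Delta\rfloor=0$. As in \cite[2.36]{KM98}, there is a sequence of blow ups of strata $\rho:\XX'\to\XX$ with
$$K_{\XX'}+\Delta'=\rho^*(K_\XX+\Delta)+E,$$
where $E\ge0$ is exceptional, $\Delta'\ge0$, $\lfloor\Delta'\rfloor=0$, and the components of $\Delta'$ are disjoint. We replace $(\XX,\Delta)$ by $(\XX',\Delta')$. In case (b) we also replace $D$ by the sum of $\rho^*D$ and a large multiple of $\lceil E\rceil$. The volumes do not change.

In case (a) we then pass to a local \'etale extension of the valuation ring with the same residue field. We may thus assume that each component of $\Delta$ has connected, hence irreducible, intersection with $Z$.

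Fix $0<v<\vol(K_Z+\Delta_Z)$. By Fujita approximation and $(\mathrm R_n)$, there are a birational morphism $\pi:Z'\to Z$ from a regular projective variety and a $\Q$-divisor $C$ with snc support such that
$$P:=K_{Z'}+C\le\pi^*(K_Z+\Delta_Z),\qquad P\text{ is ample},\qquad P^d>v.$$
Decreasing $C$ slightly, we may assume that $rC$ and $rG$ are integral for some power $r$ of $p$. Write $C=C^+-\Phi$ as the difference of its positive and negative parts.

The pair $(Z,\Delta_Z)$ is terminal, so $\Supp\Phi$ contains the exceptional locus of $\pi$. We view $U=Z'\setminus\Supp\Phi$ as an open subset of $Z$. There is a $\Q$-divisor $0\le\Theta\le\Delta$, with all components meeting $Z$, such that $\Theta|_Z=\pi_*C^+$. Put
$$L=K_\XX+\Theta+f^*G.$$
Then $\pi_*P\le L|_Z$, and the two divisors agree on $U$.

\smallskip
\noindent\emph{Step 2. A threshold.}
Fix a very ample divisor $A$ on $\XX$, and write $A$ also for its pullback to $Z'$. In case (a), all divisors on $\XX$ are chosen not to contain $Z$. For an integral divisor $N$ on $\XX$ we define $\RR(N)\subset H^0(Z,N)$ as follows. In case (a) it is the image of $H^0(\XX,N)$. In case (b) it is the span of $H^0(\XX,N)$ over the field $\kappa^p$. In both cases $\RR(N)\cdot\RR(N')\subset\RR(N+N')$.

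Call a rational number $s>0$ \emph{good} if
\begin{equation}\label{e-good}
H^0(Z',l(P+sA))\subset\RR(l(L+sA))
\end{equation}
for all sufficiently divisible $l$. It is enough to check \eqref{e-good} for one $l$ such that $l(L+sA)$ is integral and $l(P+sA)$ is integral and very ample.

If $L+sA$ is ample, then $s$ is good. In case (a) this is Serre vanishing. In case (b) it holds because $F_*f_*\OO_\XX(l(L+sA))$ is globally generated for $l$ large and divisible.

If $s$ is good, so is every rational $s'>s$. Indeed, apply Fujita vanishing to the kernel of a surjection $\OO_{Z'}^{\oplus a}\to\OO_{Z'}(A)$ given by sections on $\XX$. For $l$ large and divisible and all $i\ge0$, it shows that $H^0(Z',l(P+sA)+(i+1)A)$ consists of sums of products of elements of $H^0(\XX,A)$ and of $H^0(Z',l(P+sA)+iA)$.

Let $s_0$ be the infimum of the good numbers. We will prove that $s_0=0$.

\begin{claim}\label{c-open}
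Let $N$ be an integral divisor on $\XX$, and let $Q$ be a very ample divisor on $Z'$ which agrees with $N$ on $U$. Suppose that $H^0(Z',Q)\subset\RR(N)$. Then, for every integral divisor $N_0$ on $\XX$ and all sufficiently divisible $l$, the divisor $N_0+lN$ is globally generated at every point of $U$.
\end{claim}
\begin{proof}
Let $z\in U$. Choose generators $u_0,\dots,u_a$ of $H^0(\XX,N)$ with $u_0(z)\ne0$. The functions $u_i/u_0$ define a morphism $\psi$ from $\XX_{u_0}=\{u_0\ne0\}$ to an affine space, over $Y$ in case (a) and over $k$ in case (b).

The ratios of sections of $Q$ include the elements of $\kappa$, and they generate $\OO_{Z,z}$ up to localization. In case (a), this shows that $\psi|_Z$ is unramified at $z$. In case (b), it shows that $\OO_{\XX,z}=\OO_{Z,z}$ is a localization of $\kappa^p[u_1/u_0,\dots,u_a/u_0]$. Since $d(\kappa^p)=0$, the morphism $\psi$ is unramified at $z$. In both cases $\psi$ is quasi-finite at $z$.

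By Zariski's main theorem \cite[Tag 03GW]{Stacks}, there is a regular function $g$ on $\XX_{u_0}$ whose nonvanishing locus is an affine neighborhood of $z$. For $l\gg0$, this neighborhood is the nonvanishing locus of the section $gu_0^l$ of $lN$. Every section of $N_0$ on it extends to $\XX$ after multiplication by a power of $gu_0^l$. We conclude because $U$ is quasi-compact.
\end{proof}

\noindent\emph{Step 3. Lifting by the trace.}
Suppose that $s_0>0$. There are arbitrarily large multiples $j$ of $r$ with $\{js_0\}<s_0$. For such a $j$, put $h=\lfloor js_0\rfloor$. Then
$$\frac hj\le s_0<\frac h{j-1},$$
so $h/(j-1)$ is good. Put
\begin{align*}
M&=(j-1)P+hA,& M_\XX&=(j-1)L+hA,\\
Q&=jP+hA+\lceil\Phi\rceil,& N&=jL+hA.
\end{align*}
The coefficients of $C$ are less than $1$, so $\lceil-C\rceil=\lceil\Phi\rceil$ and $Q=K_{Z'}+\lceil M\rceil$. We fix $j$ so large that $Q$ is very ample and Lemma \ref{l-trace} applies. We claim that
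\begin{equation}\label{e-step}
H^0(Z',Q)\subset\RR(N).
\end{equation}

First, $N=K_\XX+M_\XX+\Theta+f^*G$ with $\Theta\ge0$. This implies that
\begin{equation}\label{e-tr}
\Tr^e\big(\RR(K_\XX+qM_\XX)\big)\subset\RR(N)\qquad\text{for }q\gg0.
\end{equation}
In case (a), the reason is that the trace of $Z$ is the restriction of the map $u\mapsto\Tr^e(\varpi^{q-1}u)$ on $\XX$, where $\varpi$ is a uniformizer. In case (b), Lemma \ref{l-sesh}(1) on $Y$ gives $\kappa=\kappa^{pq}\cdot H^0(Y,qG)$. Hence
$$\RR(K_\XX+qM_\XX)\subset\kappa^{pq}\cdot H^0\big(\XX,K_\XX+q(N-K_\XX)\big),$$
and $\Tr^e$ maps the right hand side into $\kappa^p\cdot H^0(\XX,N)$.

Next, choose a multiple $l_1$ of $r$ such that $l_1M$ is very ample and $H^0(Z',lM)\subset\RR(lM_\XX)$ whenever $l_1\mid l$. Choose a power $a_0\ge r$ of $p$ such that $q\equiv a_0\pmod{l_1}$ for infinitely many $q$. Apply Claim \ref{c-open} to $l_1M_\XX$ and $N_0=K_\XX+a_0M_\XX$. We obtain an integer $a\equiv a_0\pmod{l_1}$ and a nonzero $g\in\RR(K_\XX+aM_\XX)$. For all large $q\equiv a\pmod{l_1}$,
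$$\RR(K_\XX+qM_\XX)\supset g\cdot H^0(Z',(q-a)M)\supset H^0(Z',K_{Z'}+qM-D_0),$$
where $D_0\ge0$ does not depend on $q$. Now \eqref{e-step} follows from \eqref{e-tr} and Lemma \ref{l-trace}.

\smallskip
\noindent\emph{Step 4. Crossing the threshold.}
By \eqref{e-step} and Claim \ref{c-open}, there is an $l_2$ such that $l_2N-A$ is globally generated at every point of $U$. Its sections generate a fractional ideal $\mathcal J$ on $Z'$, which equals $\OO(l_2Q-A)$ on $U$. So $\mathcal J\supset\OO(l_2Q-A-c\lceil\Phi\rceil)$ for some $c$.

For $l\gg0$ we have $H^0(Z',lQ)\subset\RR(lN)$. By Serre vanishing, it follows that for $l\gg0$
\begin{align*}
\RR\big((l+l_2)N-A\big)&\supset H^0\big(Z',\mathcal J(lQ)\big)\\
&\supset H^0\big(Z',(l+l_2)(jP+hA)-A\big).
\end{align*}
The second inclusion holds once $l+l_2\ge c$; this is where the extra term $\lceil\Phi\rceil$ in $Q$ is used. The last divisor is very ample for $l\gg0$, since $h\ge1$. Hence the number $\frac1j\big(h-\frac1{l+l_2}\big)<s_0$ is good. This contradiction proves that $s_0=0$.

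\smallskip
\noindent\emph{Step 5. Conclusion.}
Every rational $s>0$ is good, and $(P+sA)^d>v$.

In case (a), $\dim_\kappa\RR(N)$ is at most the rank of $H^0(\XX,N)$ for every $N$. So $K_\XX+\Delta+sA$ has volume greater than $v$ on the generic fiber, for all $s>0$. Let $s\to0$.

In case (b), choose $s$ so small that $L+sA\prec tD$. For $l$ large and divisible, $\lceil lt\rceil D-l(L+sA)$ has a nonzero section. By \eqref{e-good},
$$l^dv\le\deg_\kappa\big(\kappa\cdot H^0(\XX,l(L+sA))\big)\le\lceil lt\rceil^d\vol_\kappa(D).$$
Let $l\to\infty$. In both cases, we finish by letting $v$ tend to $\vol(K_Z+\Delta_Z)$.
\end{proof}

\section{On birationally bounded pairs over imperfect fields}

\begin{prop}\label{p-bdd}
Fix a positive integer $V$ and a DCC set $I\subset[0,1]$. Consider the projective snc pairs $(Z,B)$ of dimension $d$, with $1\le d\le n$, such that
\begin{enumerate}
\item the ground field $\kappa$ is infinite and $[\kappa:\kappa^p]\le p^n$,
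\item the coefficients of $B$ lie in $I$, and
\item there is a free divisor $M$, defining a birational morphism, with
$$\vol(K_Z+\lceil B\rceil+(d+2)M)\le V.$$
\end{enumerate}
Then the volumes $\vol(K_Z+B)$ form a DCC set. In particular, the nonzero ones have a positive lower bound.
\end{prop}

We first bound some degrees (cf.\ \cite[3.2]{HMX13} and \cite[5.2]{Sato24}).

\begin{lemma}\label{l-deg}
For such a pair, $M^d\le V$ and $\lceil B\rceil\cdot M^{d-1}\le V$. Moreover, there are sections $t_0,\dots,t_N$ of $M$, where $N=n+V$, such that $t_0,\dots,t_d$ have no common zero and $(t_0:\dots:t_N)$ is birational onto its image.
\end{lemma}
\begin{proof}
By Lemma \ref{l-gen}, $K_Z+(d+1)M$ has a nonzero section. Hence $M^d\le V$.

It also follows that $|K_Z+\lceil B\rceil+(d+1)M|$ has a member containing $\lceil B\rceil$. By Lemma \ref{l-gen} again, a component of $B$ which is not contracted by $M$ is not a fixed component of this system. Let $M'$ be its moving part, on a model where it is free. Then
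$$\lceil B\rceil\cdot M^{d-1}\le M'\cdot M^{d-1}\le(M'+M)^d\le V.$$

General sections $t_0,\dots,t_d$ define a morphism $Z\to\PP^d$ of degree $M^d\le V$. At most $V$ further ratios are needed to generate the function field.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-bdd}]
Suppose that $(Z_i,B_i)$ is a sequence of such pairs, over fields $\kappa_i$, whose volumes $v_i$ are strictly decreasing. We may assume that $d$ and $[\kappa_i:\kappa_i^p]$ are constant. Fix a nonprincipal ultrafilter on $\N$. ``Almost all $i$'' and limits refer to this ultrafilter.

Let $\kappa_\infty$ be the ultraproduct of the $\kappa_i$. A choice of $p$-bases of the $\kappa_i$ gives a finite $p$-basis of $\kappa_\infty$. So $\kappa_\infty$ is $F$-finite. The derivations dual to this $p$-basis are the ultraproducts of the corresponding derivations of the $\kappa_i$.

\smallskip
\noindent\emph{Step 1. A common model.}
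Let $Z_{0,i}\subset\PP^N_{\kappa_i}$ be the birational image of $Z_i$ given by Lemma \ref{l-deg}. For $a>d$, the sections $t_0,\dots,t_d,t_a$ satisfy a homogeneous equation of degree at most $V$ which is monic in $t_a$. The variety $Z_{0,i}$ is an irreducible component of the zero locus of these equations. The components of $B_i$ which are not contracted by $Z_i\to\PP^d$ map into a hypersurface $S_i\subset\PP^d$ of degree at most $V$.

We use the bounds of van den Dries and Schmidt \cite{DS84}, which hold uniformly over all fields. The minimal primes of a polynomial ideal generated in bounded degree are generated in bounded degree. Also, a sequence of ideals generated in bounded degree defines a prime ideal over the ultraproduct if and only if almost all of them are prime. Thus the $Z_{0,i}$ and the $S_i$ define a variety $Z_{0,\infty}$ and a hypersurface $S_\infty$ over $\kappa_\infty$.

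By $(\mathrm R_n)$ there is a projective birational morphism $T_\infty\to Z_{0,\infty}$ with the following property. There is a reduced divisor $\Sigma$ such that $(T_\infty,\Sigma)$ is snc, and $\Sigma$ contains both the preimage of $S_\infty$ and the locus where $T_\infty\to\PP^d$ is not quasi-finite.

These data are defined over a finitely generated $\mathbb F_p$-algebra $\Lambda\subset\kappa_\infty$. The inclusion is induced by homomorphisms $\Lambda\to\kappa_i$, defined for almost all $i$. By base change we obtain $T_i\to Z_{0,i}$ and a divisor on $T_i$, still denoted by $\Sigma$. Any nonzero element of $\Lambda$ may be inverted, so constructible geometric properties pass from $T_\infty$ to almost all $T_i$.

Two further properties pass to almost all $i$. The integrality of $T_\infty$ and of its strata does so by \cite{DS84}. Regularity does so by the Jacobian criterion involving the derivations of the ground field \cite[30.5]{Matsumura86}, because this criterion is certified by finitely many polynomial identities. Hence, for almost all $i$:
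\begin{itemize}
\item $(T_i,\Sigma)$ is an snc pair, birational to $Z_i$, with the same strata as $(T_\infty,\Sigma)$;
\item a prime divisor on $T_i$ which is not in $\Sigma$ maps onto a divisor of $\PP^d$ not contained in $S_i$. It is therefore a divisor on $Z_i$, and it is not a component of $B_i$.
\end{itemize}

\noindent\emph{Step 2. Toroidal valuations.}
The log discrepancy $a(E,T_i,\Sigma)$ of a divisor $E$ over $T_i$ is a nonnegative integer. It is zero exactly when $E$ is \emph{toroidal}, that is, a monomial valuation at the generic point of a stratum, with a primitive vector $w(E)$ of positive integer weights (see \cite[\S2.1]{Kollar13}). We identify the toroidal divisors for different $i$ by their strata and weights.

Put $\alpha_i(E)=1-\mult_EB_i$ if $E$ is a divisor on $Z_i$, and $\alpha_i(E)=0$ otherwise. For a rational $m$-canonical form $\sigma$, put $\nu_E(\sigma)=\ord_E(\sigma)+m$. Since $(Z_i,B_i)$ is log canonical, $\sigma\in H^0(m(K_{Z_i}+B_i))$ if and only if $\nu_E(\sigma)\ge m\alpha_i(E)$ for all $E$.

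By Step 1, these inequalities force $\sigma\in H^0(m(K_{T_i}+\Sigma))$. For such a $\sigma$ we have $\nu_E(\sigma)\ge m\cdot a(E,T_i,\Sigma)$, so the inequality is automatic when $E$ is not toroidal. Thus $\sigma\in H^0(m(K_{Z_i}+B_i))$ if and only if
\begin{equation}\label{e-tor}
\begin{gathered}
\sigma\in H^0(m(K_{T_i}+\Sigma))\quad\text{and}\\
\nu_E(\sigma)\ge m\alpha_i(E)\ \text{ for all toroidal }E.
\end{gathered}
\end{equation}

For $E$ toroidal, let $\alpha(E)=\lim_i\alpha_i(E)$. The numbers $\alpha_i(E)$ and $\alpha(E)$ lie in the closure of $\{0,1\}\cup(1-I)$, which satisfies the ACC. In particular, for each $E$ we have $\alpha_i(E)\ge\alpha(E)$ for almost all $i$.

Write $E'\le E$ if $E'$ and $E$ have the same stratum, $w(E')\le w(E)$ in each coordinate, and $\alpha(E')\ge\alpha(E)$. By Dickson's lemma and the ACC, every infinite sequence has an infinite nondecreasing subsequence. So there is a finite set $\mathcal E$ such that every toroidal $E$ satisfies $E'\le E$ for some $E'\in\mathcal E$.

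Choose a sequence of blow ups of strata $\rho:T'\to T$, the same for all $i$ and for $\infty$, such that the members of $\mathcal E$ are divisors on $T'$. Put
$$B'=\sum_E(1-\alpha(E))E,$$
where $E$ runs over the components of $\rho^{-1}(\Sigma)$. Let $v=\vol(K_{T'_\infty}+B')$. After enlarging $\Lambda$, we may assume that it is regular, and that $T'$ and all the intersections of components of $\rho^{-1}(\Sigma)$ are flat and projective over $\Lambda$.

\smallskip
\noindent\emph{Step 3. We have $v_i\le v$ for almost all $i$.}
For almost all $i$, we have $\alpha_i\ge\alpha$ on the finitely many components of $\rho^{-1}(\Sigma)$. Then \eqref{e-tor} gives $v_i\le\vol(K_{T_i'}+B')$.

Let $\mathfrak q$ be the kernel of $\Lambda\to\kappa_i$. The fiber over $\mathfrak q$ is an integral snc pair, since it becomes one after a field extension. A regular system of parameters of $\Lambda_{\mathfrak q}$ joins $\mathfrak q$ to the generic point of $\Spec\Lambda$ by a chain of discrete valuation rings. Start from $\mathfrak q$. By flatness and properness, the family over each of these rings is as in case (a) of Theorem \ref{t-lift}, and its generic fiber is again an integral snc pair. Volumes are unchanged by field extensions. So Theorem \ref{t-lift} gives $\vol(K_{T_i'}+B')=v$.

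\smallskip
\noindent\emph{Step 4. We have $\lim v_i\ge v$.}
Fix a rational number $\tau>0$. Write $|w(E)|$ for the sum of the weights, which is the multiplicity of $\Sigma$ along $E$. Only finitely many toroidal $E$ have $\tau|w(E)|<1$. Hence, for almost all $i$,
\begin{equation}\label{e-unif}
\alpha_i(E)\le\alpha(E)+\tau|w(E)|\quad\text{for \emph{all} toroidal }E.
\end{equation}

Suppose that $m\tau$ is an integer and that $0\ne\sigma\in H^0(m(K_{T_i'}+B'-\tau\rho^*\Sigma))$. Then $\sigma$ is a section of $m(K_{T_i}+\Sigma)$, and its divisor is $m\tau\Sigma+D$ with $D\ge0$. For $E\in\mathcal E$ we have $\mult_ED\ge m\alpha(E)$. A monomial valuation increases with its weights, so the same inequality holds for every toroidal $E$. By \eqref{e-unif},
$$\nu_E(\sigma)=m\tau|w(E)|+\mult_ED\ge m\alpha_i(E).$$
Thus $\sigma$ satisfies \eqref{e-tor}. By semicontinuity over $\Lambda$, we conclude that for almost all $i$
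$$v_i\ge\vol(K_{T_i'}+B'-\tau\rho^*\Sigma)\ge\vol(K_{T'_\infty}+B'-\tau\rho^*\Sigma).$$
Now take the limit in $i$, and then let $\tau\to0$.

\smallskip
Steps 3 and 4 give $v_i\le\lim_jv_j$ for almost all $i$. This is impossible for a strictly decreasing sequence.
\end{proof}

\section{On the boundedness of pairs of log general type}
We may assume that $1\in I$. Let $\delta$ be the smallest positive element of $I$. If $X'\to X$ is a log resolution of a log canonical pair $(X,\Delta)$, we write $\Delta'$ for the sum of the strict transform of $\Delta$ and the reduced exceptional divisor. Then $H^0(m(K_{X'}+\Delta'))=H^0(m(K_X+\Delta))$ for all $m$. So it suffices to prove Theorem \ref{t-main} for snc pairs.

Let $(X,\Delta)\in\mathfrak D$ be an snc pair with $K_X+\Delta$ big. Put
$$\Sigma=\lceil\Delta\rceil,\qquad D_m=m(K_X+\Delta)+K_X+\Sigma,\qquad e_0=\max\{pn,\,4n/\delta\}.$$
If $\varepsilon(D_m)>e_0$, then Lemma \ref{l-sesh} shows that
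\begin{equation}\label{e-two}
K_X+\lceil D_m\rceil\text{ is separating}\qquad\text{and}\qquad K_X+\tfrac\delta2D_m\succeq0.
\end{equation}

\begin{prop}\label{p-key}
There is an integer $m_1=m_1(n,p,I)$ such that $\varepsilon(D_{m_1})>e_0$ for every such pair.
\end{prop}
\begin{proof}
Since $K_X+\Delta$ is big, $\varepsilon(D_m)$ increases to infinity with $m$. Let $m$ be the least positive integer with $\varepsilon(D_m)>e_0$. We must bound $m$, and we may assume that $m\ge2$.

Put $H=2(K_X+\lceil D_m\rceil)$. It is separating by \eqref{e-two}. By Lemma \ref{l-sesh}(2), the divisor $H-K_X=K_X+2\lceil D_m\rceil$ has a nonzero section. Using \eqref{e-two} and $\lceil D_m\rceil\le D_m+\Sigma$, we get
$$D_m\preceq H\preceq4D_m\preceq8D_{m-1}.$$
Hence $\varepsilon(H)\le8e_0$.

Let $c=(n+2)(n+3)+3$. For $V\in\N$, let $v(V)\in(0,1]$ be a lower bound for the nonzero volumes in Proposition \ref{p-bdd}, applied with the constant $c^nV$. We apply Theorem \ref{t-fib} with
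$$c_0=8e_0\qquad\text{and}\qquad\eta(V)=\frac{v(V)}{2V}.$$
We obtain $V\le V_{\max}$, a map $f:X\dashrightarrow Y$ and a divisor $G$, where $G=0$ if $Y$ is a point.

Let $\pi:X'\to X$ be a log resolution on which $f$ is a morphism and the moving part $M$ of $|(n+3)H|$ is free. By Lemma \ref{l-bir}, the system $|K_X+(n+2)H|$ is birational. Hence $M$ defines a birational morphism. Put $\Sigma'=\lceil\Delta'\rceil$. Let $Z$ be the generic fiber of $X'\to Y$, and let $d=\dim Z\ge1$.

Let $H'$ be the sum of $\pi^*H$ and a large multiple of the reduced exceptional divisor. Then $\vol_\kappa(H')=\vol_\kappa(H)\le V$, and
\begin{gather*}
m(K_{X'}+\Delta')\preceq H',\qquad K_{X'}+\Sigma'\preceq H',\\
M\preceq(n+3)H',\qquad f^*G\prec\eta(V)H'.
\end{gather*}

Let $A$ be a small ample $\Q$-divisor on $X'$. By Bertini's theorem, there is $\Xi\sim_\Q(d+2)M+A$ such that $\Xi\ge0$ and $(X',\Sigma'+\Xi)$ is an snc pair. We have $K_{X'}+\Sigma'+\Xi+f^*G\prec cH'$. By Theorem \ref{t-lift},
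$$\vol\big(K_Z+\Sigma'|_Z+(d+2)M|_Z\big)\le c^nV.$$
So Proposition \ref{p-bdd} applies to $(Z,\Delta'|_Z)$. The divisor $K_Z+\Delta'|_Z$ is big, since $K_{X'}+\Delta'$ is big. Applying Theorem \ref{t-lift} to $(X',\Delta')$, we get
$$v(V)\le\vol(K_Z+\Delta'|_Z)\le\Big(\frac1m+\frac{v(V)}{2V}\Big)^dV.$$
This forces $m\le2V/v(V)$. There are only finitely many possible values of $V$, so $m$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Let $(X,\Delta)$ be an snc pair with $K_X+\Delta$ big. Put $D=D_{m_1}$ and $a=1+\frac\delta2(m_1+1)$. Since $\Delta\ge\delta\Sigma$,
$$a(K_X+\Delta)-\big(K_X+\tfrac\delta2D\big)=\big(1+\tfrac\delta2\big)\Delta-\tfrac\delta2\Sigma\ \ge\ \tfrac\delta2\Sigma.$$
By \eqref{e-two} it follows that
\begin{equation}\label{e-sigma}
\Sigma\preceq a_1(K_X+\Delta),\qquad\text{where }a_1=2a/\delta.
\end{equation}
This proves (3), with $\gamma=1/(2a_1)$.

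The divisor $H_1=K_X+\lceil D\rceil$ is separating, and
$$H_1\preceq2D\preceq2(m_1+1+a_1)(K_X+\Delta).$$
On the other hand,
$$\lfloor m(K_X+\Delta)\rfloor-K_X\ge(m-1)(K_X+\Delta)-\Sigma\succeq(m-1-a_1)(K_X+\Delta).$$
So there is an integer $m_0=m_0(n,p,I)$ such that $\lfloor m(K_X+\Delta)\rfloor-K_X\succ(n+1)H_1$ for all $m\ge m_0$. Now (2) follows from Lemma \ref{l-bir}.

To prove (1), it is enough to consider the pairs with $0<\vol(K_X+\Delta)\le v$, for a fixed $v$. Let $X'\to X$ be a log resolution on which the moving part $M$ of $|\lfloor m_0(K_X+\Delta)\rfloor|$ is free. By (2), $M$ defines a birational morphism. Pushing forward to $X$ and using \eqref{e-sigma}, we get
$$\vol\big(K_{X'}+\lceil\Delta'\rceil+(n+2)M\big)\le\big(1+a_1+(n+2)m_0\big)^nv.$$
Thus Proposition \ref{p-bdd} applies to the pairs $(X',\Delta')$, with $\kappa=k$ and $d=n$. This proves (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-main}]
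Apply Lemma \ref{l-deg} to the pair $(X',\Delta')$ and the divisor $M$ of the last paragraph, and let $X_0$ be the image of $X'$. Every divisor on the normalization of $X_0$ is a divisor on $X'$. If it is a component of $\Delta$, or is exceptional over $X$, then it is a component of $\Delta'$. So the bounds on $M^n$ and $\lceil\Delta'\rceil\cdot M^{n-1}$ give the result.
\end{proof}

\begin{thebibliography}{HMX14}

\bibitem[Ale94]{Alexeev94} V. Alexeev, \emph{Boundedness and $K^2$ for log surfaces}, Internat. J. Math. 5 (1994).

\bibitem[AI20]{AI20} F. Ambro and A. Ito, \emph{Successive minima of line bundles}, Adv. Math. 365 (2020).

\bibitem[B+23]{BMP23} B. Bhatt, L. Ma, Zs. Patakfalvi, K. Schwede, K. Tucker, J. Waldron and J. Witaszek, \emph{Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic}, Publ. Math. IH\'ES 138 (2023).

\bibitem[Bir16]{Birkar16} C. Birkar, \emph{Existence of flips and minimal models for 3-folds in char $p$}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

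\bibitem[BW17]{BW17} C. Birkar and J. Waldron, \emph{Existence of Mori fibre spaces for 3-folds in char $p$}, Adv. Math. 313 (2017).

\bibitem[CJS20]{CJS20} V. Cossart, U. Jannsen and S. Saito, \emph{Desingularization: invariants and strategy}, Lecture Notes in Math. 2270, Springer, 2020.

\bibitem[CP19]{CP19} V. Cossart and O. Piltant, \emph{Resolution of singularities of arithmetical threefolds}, J. Algebra 529 (2019).

\bibitem[Cut15]{Cutkosky15} S. D. Cutkosky, \emph{Teissier's problem on inequalities of nef divisors}, J. Algebra Appl. 14 (2015).

\bibitem[Das20]{Das20} O. Das, \emph{Boundedness of log-pluricanonical maps for surfaces of log-general types in positive characteristic}, arXiv:2003.13324.

\bibitem[dFM09]{dFM09} T. de Fernex and M. Musta\c{t}\u{a}, \emph{Limits of log canonical thresholds}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem[DS84]{DS84} L. van den Dries and K. Schmidt, \emph{Bounds in the theory of polynomial rings over fields. A nonstandard approach}, Invent. Math. 76 (1984).

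\bibitem[EKL95]{EKL95} L. Ein, O. K\"uchle and R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).

\bibitem[Eji17]{Ejiri17} S. Ejiri, \emph{Weak positivity theorem and Frobenius stable canonical rings of geometric generic fibers}, J. Algebraic Geom. 26 (2017).

\bibitem[Eke88]{Ekedahl88} T. Ekedahl, \emph{Canonical models of surfaces of general type in positive characteristic}, Publ. Math. IH\'ES 67 (1988).

\bibitem[HK19]{HK19} C. Hacon and S. Kov\'acs, \emph{On the boundedness of slc surfaces of general type}, Ann. Sc. Norm. Super. Pisa 19 (2019).

\bibitem[HM06]{HM06} C. Hacon and J. M\textsuperscript{c}Kernan, \emph{Boundedness of pluricanonical maps of varieties of general type}, Invent. Math. 166 (2006).

\bibitem[HM10]{HM10} C. Hacon and J. M\textsuperscript{c}Kernan, \emph{Existence of minimal models for varieties of log general type II}, J. Amer. Math. Soc. 23 (2010).

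\bibitem[HMX13]{HMX13} C. Hacon, J. M\textsuperscript{c}Kernan and C. Xu, \emph{On the birational automorphisms of varieties of general type}, Ann. of Math. 177 (2013).

\bibitem[HMX14]{HMX14} C. Hacon, J. M\textsuperscript{c}Kernan and C. Xu, \emph{ACC for log canonical thresholds}, Ann. of Math. 180 (2014).

\bibitem[HW22]{HW22} C. Hacon and J. Witaszek, \emph{The minimal model program for threefolds in characteristic 5}, Duke Math. J. 171 (2022).

\bibitem[HX15]{HX15} C. Hacon and C. Xu, \emph{On the three dimensional minimal model program in positive characteristic}, J. Amer. Math. Soc. 28 (2015).

\bibitem[HwK03]{HK03} J.-M. Hwang and J. Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. 325 (2003).

\bibitem[Jia26]{Jiang26} X. Jiang, \emph{Boundedness and Kawamata--Viehweg vanishing for threefolds of Fano type in large characteristic}, arXiv:2611.32354.

\bibitem[Kee03]{Keeler03} D. Keeler, \emph{Ample filters of invertible sheaves}, J. Algebra 259 (2003).

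\bibitem[Kee08]{Keeler08} D. Keeler, \emph{Fujita's conjecture and Frobenius amplitude}, Amer. J. Math. 130 (2008).

\bibitem[Kol13]{Kollar13} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

\bibitem[KM98]{KM98} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[KW21]{KW21} J. Koll\'ar and J. Witaszek, \emph{Resolution and alteration with ample exceptional divisor}, preprint, 2021.

\bibitem[Laz04]{Lazarsfeld04} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[Mat86]{Matsumura86} H. Matsumura, \emph{Commutative ring theory}, Cambridge Univ. Press, 1986.

\bibitem[MS14]{MS14} M. Musta\c{t}\u{a} and K. Schwede, \emph{A Frobenius variant of Seshadri constants}, Math. Ann. 358 (2014).

\bibitem[Nak03]{Nakamaye03} M. Nakamaye, \emph{Seshadri constants and the geometry of surfaces}, J. Reine Angew. Math. 564 (2003).

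\bibitem[PeS26]{PS26} A. Perry and S. Schreieder, \emph{Resolution of singularities in large characteristic}, in: Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.

\bibitem[PoS14]{PS14} M. Popa and C. Schnell, \emph{On direct images of pluricanonical bundles}, Algebra Number Theory 8 (2014).

\bibitem[RG71]{RG71} M. Raynaud and L. Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. 13 (1971).

\bibitem[Sat24]{Sato24} K. Sato, \emph{Boundedness of weak Fano threefolds with fixed Gorenstein index in positive characteristic}, arXiv:2403.02596.

\bibitem[Sch14]{Schwede14} K. Schwede, \emph{A canonical linear system associated to adjoint divisors in characteristic $p>0$}, J. Reine Angew. Math. 696 (2014).

\bibitem[Siu98]{Siu98} Y.-T. Siu, \emph{Invariance of plurigenera}, Invent. Math. 134 (1998).

\bibitem[Sta]{Stacks} The Stacks Project Authors, \emph{The Stacks Project}.

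\bibitem[Tak06]{Takayama06} S. Takayama, \emph{Pluricanonical systems on algebraic varieties of general type}, Invent. Math. 165 (2006).

\bibitem[Tsu06]{Tsuji06} H. Tsuji, \emph{Pluricanonical systems of projective varieties of general type I, II}, Osaka J. Math. 43 (2006) and 44 (2007).

\bibitem[Zha20]{Zhang20} L. Zhang, \emph{Frobenius stable pluricanonical systems on threefolds of general type in positive characteristic}, arXiv:2010.08897.

\end{thebibliography}
\end{document}
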